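# The Alon–Wei conjecture for large graphs, and the threshold for prescribing degree counts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alon and Wei conjectured that every $d$-regular graph on $n$ vertices has a spanning subgraph in which each degree $0,\dots,d$ occurs $n/(d+1)\pm2$ times. We prove this for all sufficiently large $n$ and all $d$, with the asymptotically optimal error $1+o(1)$ in place of $2$. We also show that for $d\le cn^{2/3}$, every vector of degree counts within $1$ of uniform is attained exactly, subject only to the size and parity conditions. This range is best possible up to the constant $c$. The previous range was $d\le n^{1/12-\varepsilon}$.

## 1. Introduction

Graphs are finite and simple. Let $G$ be $d$-regular on $n$ vertices, and put
$$m=\frac n{d+1}.$$
For a spanning subgraph $H$, let $n_i(H)$ be the number of vertices of degree $i$ in $H$. Alon and Wei [2] conjectured that some $H$ satisfies $|n_i(H)-m|\le2$ for all $0\le i\le d$.

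Call $q\in\mathbb Z_{\ge0}^{d+1}$ *admissible* if $\sum_iq_i=n$ and $\sum_iiq_i$ is even. We say that $G$ *realizes* $q$ if some spanning subgraph $H$ has $n_i(H)=q_i$ for all $i$.

### Previous results

The asymptotic statement $n_i(H)=(1+o(1))m$ was proved in increasing ranges of $d$ by Frieze, Gould, Karoński and Pfender [6], Alon and Wei [2], and Fox, Luo and Pham [5]. Montgomery, Pokrovskiy and Sudakov [11] proved it for all $d=o(n)$.

Ma and Xie [10] obtained additive error $2d^2$. They also settled the cubic case of the conjecture, as did Lužar, Przybyło and Soták [9]. The widest range in which the conjecture was known comes from the following theorem.

**Theorem A** (Cao, Tang and Wu [3]). *Let $\varepsilon>0$, $n\ge n_0(\varepsilon)$ and $2\le d\le n^{1/12-\varepsilon}$. Then every $d$-regular graph on $n$ vertices realizes every admissible $q$ with $\max_i|q_i-m|\le1$.*

### New results

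**Theorem 1.** *There is an absolute constant $C_1$ such that, for every $d$, every $d$-regular graph on $n\ge2$ vertices has a spanning subgraph $H$ with*
$$\Big|n_i(H)-\frac n{d+1}\Big|\le1+\frac{C_1}{\log n}\qquad(0\le i\le d).$$
*In particular, the Alon–Wei conjecture holds for all but at most finitely many regular graphs.*

The leading term $1$ is optimal. For $G=K_n$ we have $m=1$, and every subgraph has two vertices of the same degree.

**Theorem 2.** *There is an absolute constant $c>0$ such that, if $1\le d\le cn^{2/3}$, then every $d$-regular graph on $n$ vertices realizes every admissible $q$ with $\max_i|q_i-m|\le1$. If also $d\ge n^{1/13}$, it realizes every admissible $q$ with $\max_i|q_i-m|\le cn/d^{3/2}$.*

**Theorem 3.** *There is an absolute constant $C_2$ with the following property. Suppose $n^{1/13}\le d\le n/2$, that $4\mid d+1$ and $d+1\mid n$, and that $r$ is an integer with $C_2n/d^{3/2}\le r\le m$. Then some $d$-regular graph on $n$ vertices fails to realize some admissible $q$ with $\max_i|q_i-m|\le r$.*

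Taking $r=1$ shows that the conclusion of Theorem A fails once $d$ is a large multiple of $n^{2/3}$. So both the range $n^{2/3}$ and the radius $n/d^{3/2}$ in Theorem 2 have the optimal order.

We use Theorem A for $d<n^{1/13}$. For larger $d$ our proof is independent of it. We do not settle the conjecture for small $n$.

### Outline

We set aside a small random set $A$ and split the other vertices into a low side and a high side. An orientation of the edges between the sides defines a subgraph: keep all edges inside the high side and all edges directed into the low side. Small in-degree then means small degree on the low side and large degree on the high side.

Sections 4–6 construct an orientation whose degrees are slightly more spread out than the target. Section 7 corrects all degrees outside $A$ by putting fractional weights on the edges to $A$. Section 8 corrects the degrees in $A$ exactly. For this we pair the vertices of $A$, give each pair two target values, and postpone the choice of which vertex gets which. The pairs act as extra edges of a flow network, and this network expands even when $G$ is disconnected.

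Our random orders are a variant of the random threshold subgraph of [6, 2]. The idea of correcting degrees towards the middle, while confining the side effects to a small random set, appears in [11].

## 2. Conventions and tools

Except in the deductions of Theorems 1–3, we assume $n^{1/13}\le d<n$. Put $V=V(G)$ and $L=\log n$, so $L=d^{o(1)}$.

Fix a sufficiently large constant $C$, then a sufficiently small $w>0$, then a sufficiently small $b>0$, and let $n$ be large. **Constants implicit in $O,\Omega,\Theta$ do not depend on $C,w,b$.** The notation $o(\cdot)$ refers to $n\to\infty$ with $C,w,b$ fixed, uniformly in everything else. "Whp" means with probability $1-o(1)$.

Write $d_U(v)=|N(v)\cap U|$ and $[x]=\min\{1,\max\{0,x\}\}$. For a function $\varphi$ on $V$, write $\varphi(U)=\sum_{u\in U}\varphi(u)$.

We use the Hoeffding, Azuma and McDiarmid inequalities, and the following facts.

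**(T1) Chernoff's bound.** A sum of independent $[0,1]$-valued variables with mean $\mu$ equals $\mu+O(\sqrt{\mu L}+L)$ with probability at least $1-n^{-10}$.

**(T2) Read-$r$ sums.** Let $W_1,\dots,W_N$ be functions of independent random variables, each of which affects at most $r$ of the $W_i$. Suppose each $W_i$ takes values in an interval of length $R$, and put $W=\sum W_i$. Then
$$\operatorname{Var}W\le rNR^2/4,\qquad \mathbb P(|W-\mathbb EW|\ge t)\le2e^{-2t^2/(rNR^2)}.$$
Indeed, Finner's inequality [4] and Hoeffding's lemma give $\mathbb Ee^{\lambda(W-\mathbb EW)}\le\prod_i(\mathbb Ee^{r\lambda(W_i-\mathbb EW_i)})^{1/r}\le e^{\lambda^2rNR^2/8}$. See also [7].

**(T3) Mean central limit theorem** (see [8]). Let $X$ be a sum of independent Bernoulli variables, with $\operatorname{Var}X=\sigma^2$, and let $\mathcal N$ be standard normal. Every $1$-Lipschitz function $g$ satisfies $\mathbb Eg(X-\mathbb EX)=\mathbb Eg(\sigma\mathcal N)+O(1)$.

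**(T4) Flows.** In an undirected network, real supplies with sum zero can be routed if the total supply of every vertex set is at most the capacity of its cut. If a bipartite graph has edge weights in $[0,1]$ and integer weighted degrees, then it has a subgraph with exactly those degrees.

**Lemma 4** (random orders). *Let $\Gamma$ be a bipartite graph with at most $\min\{n,10m\Delta\}$ vertices and all degrees in $[\Delta/10,10\Delta]$. Let $X$ be one side, and let $a_v$ $(v\in X)$ be nonnegative integers. Give the vertices independent uniform times in $[0,1]$, and let $\ell(v)$ be the number of neighbours earlier than $v$. Then whp, for all integers $0\le k\le d$,*
$$\Big|\#\{v\in X:a_v+\ell(v)\le k\}-\sum_{v\in X}\Big[\frac{k+1-a_v}{d_\Gamma(v)+1}\Big]\Big|\le L^2\sqrt{m(k+1)}.$$

*Proof.* Fix $k$ and put $t=L^2\sqrt{m(k+1)}$. Given the times outside $X$, the events $a_v+\ell(v)\le k$ are independent. The conditional probability $P_v$ of such an event is the $(k+1-a_v)$-th smallest time of a neighbour of $v$. It is $0$ if this index is at most $0$, and $1$ if the index exceeds $d_\Gamma(v)$. So $p_v=\mathbb EP_v$ is the summand in the statement.

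By (T1), $|P_v-p_v|\le R$ with probability $1-O(n^{-10})$, for a suitable $R=O(L\sqrt{k+1}/\Delta)$. Truncate $P_v$ to $[p_v-R,p_v+R]$, which changes its mean by $O(n^{-10})$. Apply (T2) with $r\le10\Delta$. Since $\Delta|X|R^2=O(L^2m(k+1))$, we get $|\sum P_v-\sum p_v|\le t/2$ with probability $1-O(n^{-9})$.

On this event $\sum P_v=O(L^2m(k+1))$. By (T1), the count is then within $o(t)$ of $\sum P_v$ with conditional probability at least $1-n^{-10}$. Take a union bound over $k$. ∎

## 3. The targets and the main proposition

We treat two cases together. Each has parameters $\eta,\eta_0$, and we put $m^*=(1+\eta_0-\eta)m$.

**Case I.** Here $n\ge16d^{3/2}$ and $\eta=\eta_0=b^2/(32\sqrt d)$. The target $q$ is any admissible vector with $\max_i|q_i-m|\le b\eta m$.

**Case II.** Here $m\le L\sqrt d$, $\eta=1/(mL)$ and $\eta_0=0$, so $m^*=m-1/L$. We construct the target $q$. Put $k_1=\lfloor(1/2-b)d\rfloor$ and
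$$q_i=q_{d-i}=\lfloor m^*(i+1)\rfloor-\lfloor m^*i\rfloor\qquad(0\le i<k_1).$$
For the total to be $n$, the $d+1-2k_1$ middle entries must have an average $\tilde m$ with
$$0\le\tilde m-m\le\frac{d/L+2}{d+1-2k_1}\le\frac1{bL}.$$
Define them by $q_{k_1+i}=\lfloor\tilde m(i+1)\rfloor-\lfloor\tilde mi\rfloor$.

If $\sum iq_i$ is odd, swap two unequal consecutive middle entries. If there are none, all middle entries equal $\tilde m\ge1$, and we instead move one unit from a middle entry to an adjacent middle entry. Now $q$ is admissible and
$$\max_i|q_i-m|\le1+1/(bL).\tag{1}$$

In both cases,
$$d^{-1/2}L^{-2}\le\eta\le1/L,\qquad\eta^2n\ge d^{1/2}L^{-3}.\tag{2}$$
In particular, $m$ and $L^2\sqrt n$ are $o(\eta n)$.

Put $Q(k)=\sum_{i\le k}q_i$ and $Q'(k)=\sum_{i\ge d-k}q_i$. The targets have three properties.

* **(Q1)** For $-1\le k\le(1/2-2b)d$, both $Q(k)$ and $Q'(k)$ equal $m^*k+O(b\eta n)$ and are at most $(m^*+b\eta m)(k+1)$. In Case II they are at most $m^*(k+1)$.
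* **(Q2)** $Q(k)$ and $Q'(k)$ equal $mk+O(\eta n)$ for $-1\le k\le d$, and every $q_i$ is $O(m)$.
* **(Q3)** All but $O(\eta d)$ of the $q_i$ are at least $m/3$.

Only (Q3) in Case II needs comment. If $m^*\ge1$, all entries but at most one are at least $\lfloor m^*\rfloor\ge m/3$. If $m^*<1$, then $m<2$ and at most $2\eta k_1+3$ entries vanish.

**Proposition 5.** *In both cases, $G$ realizes $q$.*

Sections 4–8 prove this proposition. We first deduce the theorems.

*Proof of Theorem 2.* The hypothesis gives $n\ge c^{-3/2}d^{3/2}$. So for small $c$, the number $n$ is as large as we need, $n\ge16d^{3/2}$, and $cn/d^{3/2}\ge1$.

The case $d=1$ is trivial, and Theorem A covers $2\le d<n^{1/13}$. For $d\ge n^{1/13}$ use Case I, noting that $cn/d^{3/2}\le b\eta m$ when $c\le b^3/64$. ∎

*Proof of Theorem 1.* By increasing $C_1$ we may assume that $n$ is large. The case $d=0$ is trivial.

Suppose $1\le d\le cn^{2/3}$. Choose $q_i\in\{\lfloor m\rfloor,\lceil m\rceil\}$ with sum $n$, and fix the parity as in Case II. The result is admissible and within $1$ of $m$, so Theorem 2 applies.

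If $d>cn^{2/3}$, then $m\le L\sqrt d$. Use Case II and (1). ∎

*Proof of Theorem 3.* Tikhomirov and Youssef [14] proved that for fixed $\alpha\in(0,1)$ and $n^\alpha\le d\le n/2$, a uniformly random $d$-regular graph has all nontrivial eigenvalues $O_\alpha(\sqrt d)$ with probability at least $1-1/n$. So we may choose $G$ with second eigenvalue $\lambda_2=O(\sqrt d)$.

Let $q_i=m+r$ on the first and last quarters of the indices, and $q_i=m-r$ elsewhere. Then $\sum iq_i=nd/2$ is even, so $q$ is admissible.

Suppose $H$ realizes $q$. Let $\sigma_v=\pm1$ be the sign of $d_H(v)-d/2$. Then $\sum\sigma_v=0$, and
$$\begin{aligned}
\frac{n(d+1)}4+\frac{r(d+1)^2}8&=\sum_v\Big|d_H(v)-\frac d2\Big|=\sum_{uv\in E(G)}\Big(\mathbf 1_{uv\in H}-\frac12\Big)(\sigma_u+\sigma_v)\\
&\le\sum_{uv\in E(G)}\frac{1+\sigma_u\sigma_v}2\le\frac{n(d+\lambda_2)}4 .
\end{aligned}$$
Hence $r=O(n/d^{3/2})$, a contradiction for large $C_2$. ∎

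## 4. A bias for the two sides

For $y:V\to\mathbb R$, let $\langle y\rangle$ be its average over $V$, and let $\bar y_v$ be its average over $N(v)$. By regularity, $\langle\bar y\rangle=\langle y\rangle$ and $\langle\bar y^2\rangle\le\langle y^2\rangle$.

The next lemma is the source of the exponent $2/3$. Its first step is a fractional form of the bisection bound of Alon [1] and of Räty, Sudakov and Tomon [12].

**Lemma 6.** *There is $y:V\to[-b,b]$ with*
$$\langle y\rangle=0,\qquad\langle(y+\bar y)\bar y\rangle=\eta_0,\qquad\langle\bar y^2\rangle\le\eta_0,\qquad\langle|y\bar y|\rangle\le2\eta_0 .$$

*Proof.* In Case II take $y=0$. In Case I, take independent uniform signs $\xi_v$. Put $g_v=\operatorname{sgn}\sum_{u\in N(v)}\xi_u$, where $\operatorname{sgn}0=0$, and put $X_v=\xi_v+g_v$.

Let $uv$ be an edge. Then $\mathbb E\xi_u\xi_v=0$, and $\mathbb Eg_ug_v\ge0$ by Harris's inequality. Comparing the second and fourth moments of a sum of signs gives
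$$\mathbb E\xi_ug_v=\frac1d\,\mathbb E\Big|\sum_{u'\in N(v)}\xi_{u'}\Big|\ge\frac1{\sqrt{3d}}.$$
Hence $\mathbb E\langle X\bar X\rangle\ge d^{-1/2}$. By (T2), $\mathbb E\langle X\rangle^2\le4(d+1)/n\le\frac12d^{-1/2}$.

So for some outcome, $Y=(X-\langle X\rangle)/4$ satisfies $\langle Y\bar Y\rangle\ge1/(32\sqrt d)$. This vector lies in the convex set $\mathcal K=\{Y\in[-1,1]^V:\langle Y\rangle=0\}$.

Now let $Y$ maximize $\langle Y\bar Y\rangle$ on $\mathcal K$. First-order optimality gives $\langle Y'\bar Y\rangle\le\langle Y\bar Y\rangle$ for all $Y'\in\mathcal K$. Taking $Y'=(\operatorname{sgn}\bar Y-\langle\operatorname{sgn}\bar Y\rangle)/2$ yields $\langle|\bar Y|\rangle\le2\langle Y\bar Y\rangle$. The vector $y=\lambda Y$, with $\lambda^2=\eta_0/\langle(Y+\bar Y)\bar Y\rangle\le b^2$, has all the required properties. ∎

Fix this $y$, with $y=0$ in Case II, and define
$$\varphi_\pm(u)=\frac1d\sum_{v\in N(u)}\frac{1\mp y_v}{1\pm\bar y_v}=1+O(b).$$
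We have the identity
$$\frac{1\mp y}{1\pm\bar y}=1\mp(y+\bar y)+\frac{(y+\bar y)\bar y}{1\pm\bar y}.$$
Let $\psi$ and $\chi$ be the neighbourhood averages of $y+\bar y$ and $|(y+\bar y)\bar y|$, respectively. The identity and Lemma 6 give
$$\langle\varphi_\pm\rangle=1+\eta_0+O(b\eta),\qquad\varphi_\pm=1\mp\psi+O(\chi),\qquad\langle\psi^2+\chi\rangle\le7\eta.\tag{3}$$

## 5. A seed for the extreme degrees

A random order is not accurate enough near degrees $0$ and $d$. We therefore choose a few vertices for those degrees separately.

Put $\tau_i=\min\{k:Q(k)\ge i\}$ and $\tau'_i=\min\{k:Q'(k)\ge i\}$. For $1\le i\le\eta n$, (Q2) shows that both are $o(d)$. Then (Q1) gives
$$\min\{\tau_i,\tau_i'\}+1\ge\frac i{(1+\eta)m},\qquad\text{and in Case II}\quad\min\{\tau_i,\tau_i'\}+1\ge\frac i{m^*}.\tag{4}$$

Call $G$ *dense* if $m\le\sqrt d/L^5$. This can happen only in Case II. If $G$ is not dense, then
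$$\eta=d^{-1/2+o(1)},\qquad m\ge d^{1/2-o(1)}.\tag{5}$$
Put $K=d^{0.4}$.

**Lemma 7.** *There are disjoint sets $T_0,S_0$, with union $V_0$, and an orientation of the edges between them, with the following properties.*

* **(S1)** *$|V_0|=o(\eta n)$, and $d_{V_0}(v)=o(d)$ for all $v\in V$.*
* **(S2)** *The sets can be listed so that the $i$-th vertex of $T_0$ has in-degree at most $\tau_i$, and the $i$-th vertex of $S_0$ has in-degree at most $\tau_i'$.*
* **(S3)** *If $G$ is dense, then $|T_0|=|S_0|=\lceil L^5/\eta^2\rceil$.*
* **(S4)** *If $G$ is not dense, then both sets have size $\Theta(Km)$. Each contains $\Omega(Km)$ "spare" vertices, whose in-degree is $\Omega(\sqrt K)$ below the bound in (S2). Moreover,*
$$\varphi_+(S_0)\le|T_0|+md^{0.03},\qquad\varphi_-(T_0)\le|S_0|+md^{0.03}.$$

*Proof.* Suppose first that $G$ is dense. Put $j=\lceil L^5/\eta^2\rceil\le d/L^3+1$. This is both $o(d)$ and $o(\eta n)$.

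Add vertices alternately to $T_0$ and $S_0$ until both have size $j$. When we choose the $i$-th vertex of one set, the other has at most $i$ vertices. So some unused vertex has at most $di/(n-2j)<i/m^*$ neighbours in the other set. Choose it, and direct those edges into it. By (4) and integrality, (S2) holds.

Now suppose that $G$ is not dense.

*Step 1: a sparse pair of sets.* Put $p=K/d$, $\nu=pn$ and $\omega=\psi^2+\chi$. Let $X$ contain each vertex independently with probability $p$, and put
$$U=\{v\notin X:d_X(v)\le K-\sqrt K\}.$$
By the central limit theorem $\mathbb E|U|\ge0.15n$, so $|U|\ge n/10$ with probability at least $1/20$. By (T1), (3) and Markov's inequality, we can fix $X$ such that
$$|U|\ge n/10,\quad|X|=\nu+O(\sqrt{\nu L}),\quad\omega(X)\le L\eta\nu,\quad K/2\le d_X(v)\le2K\ \ (v\in V).$$

Let $X'$ contain each $v\notin X$ independently with probability
$$\frac\nu2\Big(\frac1{n-|X|}+\frac{\mathbf 1_U(v)}{|U|}\Big)\in[p/2,6p].$$
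Then $\mathbb E|X'|=\nu$ and
$$\mathbb E\,e(X,X')\le\frac\nu2\Big(\frac{d|X|}{n-|X|}+K-\sqrt K\Big).$$
Both $p$ and $\sqrt{L/\nu}$ are $o(K^{-1/2})$. By (T1) and Markov's inequality, we can therefore fix $X'$ such that:

* $|X'|=\nu+O(\sqrt{\nu L})$ and $\omega(X')\le L\eta\nu$;
* $e(X,X')\le\nu K\big(1-(\tfrac12-o(1))K^{-1/2}\big)$;
* $d_{X'}(v)\le7K$ for all $v\in V$, and $d_{X'}(v)\ge K/3$ for all $v\in X$.

*Step 2: the orientation.* Let $\Gamma=G[X,X']$. By Cauchy–Schwarz,
$$\sum_{v\in X}\frac1{d_\Gamma(v)+1}\ge\frac{|X|^2}{e(X,X')+|X|}\ge m\big(1+\tfrac13K^{-1/2}\big),$$
and the same holds for $X'$. Apply Lemma 4 to both sides, with $\Delta=K$ and $a_v=0$, and direct each edge to its later end.

By (5), $L^2/\sqrt m=o(K^{-1/2})$. So for $k+1\le K/3$, each side has at least $m(k+1)(1+\frac14K^{-1/2})$ vertices of in-degree at most $k$.

List each side by increasing in-degree. Let $X_i$ and $X'_i$ be the sets of the first $i$ vertices, and put $j=\lfloor Km/10\rfloor$. For $i\le2j$, the $i$-th vertex of either side has in-degree at most
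$$\Big\lceil\frac{i}{m(1+\frac14K^{-1/2})}\Big\rceil-1.$$
Since $\eta=o(K^{-1/2})$, (4) shows that this is at most $\min\{\tau_i,\tau_i'\}$. For $j/4\le i\le2j$ it is smaller by $\Omega(\sqrt K)$.

*Step 3: the sizes.* Interchange $X$ and $X'$ if necessary, so that $\psi(X_j)\ge\psi(X'_j)$. Put
$$S_0=X_j,\qquad j'=\lceil\varphi_+(S_0)\rceil=(1+O(b))j,\qquad T_0=X'_{j'}.$$
Restricting the orientation to these sets cannot increase in-degrees. Everything is now clear except the bound on $\varphi_-(T_0)$.

Put $\beta=L\eta$, and note that $\beta j\ge1$. Every $J\subseteq X\cup X'$ satisfies $\chi(J)=O(\beta j)$. By Cauchy–Schwarz it also satisfies $|\psi(J)|=O(\sqrt{|J|\beta j})$. By (3),
$$j'=j-\psi(X_j)+O(\beta j),\qquad\text{so}\qquad|j'-j|=O(\beta^{1/2}j).$$
Hence $\psi(T_0)=\psi(X'_j)+O(\beta^{3/4}j)$, and
$$\varphi_-(T_0)=j'+\psi(T_0)+O(\beta j)=j-\psi(X_j)+\psi(X'_j)+O(\beta^{3/4}j)\le j+O(\beta^{3/4}j).$$
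Finally, $\beta^{3/4}j\le md^{0.025+o(1)}$ by (5). ∎

## 6. The partition and the orientation

Fix the seed from Lemma 7. Put
$$D=\lceil C\eta d\rceil,\qquad\alpha=D/d,\qquad h=(d-D)/2 .$$
By (2), $d^{1/2-o(1)}\le D=o(d)$.

Place each $v\in V$ independently in $A_1$, $S_1$ or $T_1$, with respective probabilities
$$\alpha,\qquad(1-\alpha)\frac{1+y_v}2,\qquad(1-\alpha)\frac{1-y_v}2 .$$
Put $s_v=d_{S_1}(v)$ and $t_v=d_{T_1}(v)$. Let $A,S,T$ be obtained from $A_1,S_1,T_1$ by removing $V_0$.

**Lemma 8.** *Whp the following hold.*

**(P1)** *For all $v$, we have $s_v=h(1+\bar y_v)+O(\sqrt{dL})$, $t_v=h(1-\bar y_v)+O(\sqrt{dL})$, $s_v+t_v=2h+o(\eta d)$ and $d_A(v)=(1+o(1))D$. Consequently $|A|=(1+o(1))Dm$.*

**(P2)** *For all $u$,*
$$\sum_{v\in N(u)\cap T_1}\frac1{s_v+1}=\varphi_+(u)+O(\sqrt{L/d}),\qquad\sum_{v\in N(u)\cap S_1}\frac1{t_v+1}=\varphi_-(u)+O(\sqrt{L/d}).$$

**(P3)** *Both $\sum_{v\in T_1}1/(s_v+1)$ and $\sum_{v\in S_1}1/(t_v+1)$ equal $m(1+\eta_0+O(b\eta))$.*

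**(P4)** *For all integers $0\le k\le2h$,*
$$\sum_{v\in T_1}\Big[\frac{k+1}{s_v+1}\Big]+\sum_{v\in S_1}\Big(1-\Big[\frac{2h-k}{t_v+1}\Big]\Big)=mk+O(\eta n).$$

*Proof.* (P1) follows from (T1) and (S1). For (P2), use (P1) to replace the denominators by $h(1\pm\bar y_v)$, and then apply (T1).

Let $z_v$ be $s_v/h-1$, truncated to $[-\frac12,\frac12]$. No truncation occurs under (P1). The variable $z_v$ is independent of the part containing $v$, and
$$\mathbb Ez_v=\bar y_v+O(n^{-10}),\qquad\mathbb E(z_v-\bar y_v)^2=O(1/d).$$
Write $k=h(1+x)$ with $|x|\le1$. Under (P1), the first sum in (P3) and the sum in (P4) differ by $o(\eta m)$ and $o(\eta n)$, respectively, from
$$\Sigma_1=\sum_{v\in T_1}\frac1{h(1+z_v)},\qquad\Sigma_2=\sum_{v\in T_1}\Big[\frac{1+x}{1+z_v}\Big]+\sum_{v\in S_1}\Big(1-\Big[\frac{1-x}{1-z_v}\Big]\Big).$$
Moving one vertex changes $\Sigma_1$ by $O(1/d)$ and $\Sigma_2$ by $O(1)$. By McDiarmid's inequality and (2), whp they lie within $o(\eta m)$ and $o(\eta n)$ of their means, for every $k$.

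Taylor's formula gives $\mathbb E\Sigma_1=\frac nd(\langle\varphi_+\rangle+O(1/d))$. With (3), this proves the first half of (P3). The second half is symmetric.

For $\Sigma_2$, put $R(z)=\frac12\min\{\frac{1+x}{1+z},\frac{1-x}{1-z}\}$. This function is bounded and $O(1)$-Lipschitz on $[-\frac12,\frac12]$. Checking the cases $z\ge x$ and $z\le x$ gives
$$\frac{1-y}2\Big[\frac{1+x}{1+z}\Big]+\frac{1+y}2\Big(1-\Big[\frac{1-x}{1-z}\Big]\Big)=\frac{1+x}2-(y+z)R(z).$$
Therefore
$$\mathbb E\Sigma_2=\frac{nk}d-(1-\alpha)\sum_v\mathbb E\big(z_vR(z_v)\big)-(1-\alpha)\sum_vy_v\,\mathbb ER(z_v).$$
We have $\mathbb E(z_vR(z_v))=R(0)\bar y_v+O(\bar y_v^2+1/d)$. So the first sum is $O(\eta n)$ by Lemma 6.

The second sum vanishes in Case II. In Case I, $\sqrt{\operatorname{Var}s_v}/h=(1+O(b^2))d^{-1/2}$. Let $\rho$ be the expectation of $R$ at the truncation of $\mathcal N/\sqrt d$. It does not depend on $v$, and (T3) gives
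$$\mathbb ER(z_v)=\rho+O\big(|\bar y_v|+b^2d^{-1/2}+1/d\big)=\rho+O(|\bar y_v|+\eta).$$
Since $\langle y\rangle=0$ and $\langle|y\bar y|\rangle\le2\eta$, the second sum is also $O(\eta n)$. This proves (P4). ∎

Fix such a partition, and put $B=V\setminus A$. Call $T\cup T_0$ the *low side* and $S\cup S_0$ the *high side*.

Given an orientation of the edges between the sides, with in-degrees $d^-(v)$, define the *key* of $v\in B$ by
$$\kappa(v)=\begin{cases}d^-(v)&\text{on the low side},\\ d-D-d^-(v)&\text{on the high side}.\end{cases}$$
Let $Z_T(k)$ and $Z_S(k)$ count the vertices of in-degree at most $k$ on the low and high sides. Let $Z(k)$ count the vertices of $B$ with key at most $k$.

**Lemma 9.** *There is an orientation with all in-degrees at most $(1/2+b)d$ and with the following properties, where $k$ is an integer.*

* **(Z1)** *$Z_T(k)\ge Q(k)$ and $Z_S(k)\ge Q'(k)$ for $-1\le k\le d/4$.*
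* **(Z2)** *$Z_T(k)$ and $Z_S(k)$ equal $(1+\eta_0)mk+O(b\eta n)$ for $-1\le k\le(1/2-2b)d$.*
* **(Z3)** *$Z(k)=mk+O(\eta n)$ for $-1\le k\le d-D$.*
* **(Z4)** *For every $x\in[0,1]$, every vertex has $(x+O(b))d$ neighbours in $B$ with key at most $xd$.*

*Proof.* The statements for $k=-1$ are trivial.

*Construction.* Keep the orientation of the seed. Give the vertices of $\Gamma=G[S,T]$ independent uniform times $\theta_v$, and direct each edge of $\Gamma$ to its later end. Direct the $S_0$–$T$ and $T_0$–$S$ edges away from the seed, with the following exception.

If $G$ is not dense, put $k_0=d^{0.55}$. Before choosing the times, mark $\lfloor d^{0.64}\rfloor$ of these edges at each spare vertex. Direct a marked edge *into* the seed if its other end has time at most $10k_0/d$.

By (T1), whp each spare vertex receives $O(d^{0.19})=o(\sqrt K)$ marked edges, so (S2) remains true. Also, when $G$ is not dense, whp every vertex with $\theta_v>10k_0/d$ has $\ell(v)>k_0$.

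For $v\in T$, let $a_v=d_{S_0}(v)$, and let $a_v'$ count the unmarked edges from $v$ to $S_0$. Then
$$\ell(v)\le d^-(v)\le a_v+\ell(v).$$
If $G$ is not dense and $\ell(v)\le k_0$, then $d^-(v)=a_v'+\ell(v)$. The same holds for $S$, with $T_0$ in place of $S_0$. The bound on the in-degrees follows from (P1), (S1) and (S2).

Whp, Lemma 4 holds with $\Delta=d$, on both sides, for each of the offset vectors $0$, $a$ and $a'$.

*Proof of (Z2) and (Z3).* For $v\in T$, both $a_v$ and $s_v-d_\Gamma(v)$ lie in $[0,d_{V_0}(v)]$. Since $\sum_vd_{V_0}(v)=d|V_0|$, Lemma 4 gives
$$Z_T(k)=\sum_{v\in T_1}\Big[\frac{k+1}{s_v+1}\Big]+O(|V_0|+L^2\sqrt n),$$
and the error is $o(\eta n)$. The symmetric formula holds for $Z_S$. Now (P1) and (P3) give (Z2). Since $Z(k)=Z_T(k)+|S\cup S_0|-Z_S(2h-k-1)$, (P4) gives (Z3).

*Proof of (Z4).* By (T1), whp $\ell(v)=\theta_vd_\Gamma(v)+o(d)$ for all $v\in S\cup T$. Hence $d^-(v)=(\theta_v/2+O(b))d$. Each set $N(u)\cap S$ and $N(u)\cap T$ has size $(1/2+O(b))d$. By (T1), whp the distribution function of the times in each such set is uniformly within $o(1)$ of that of the uniform distribution. Together with (S1), this gives (Z4).

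*Proof of (Z1).* We treat $Z_T$; the argument for $Z_S$ is symmetric. If $Q(k)\le|T_0|$, then the first $Q(k)$ vertices of $T_0$ have in-degree at most $k$, and we are done. So assume $Q(k)>|T_0|$. Then all vertices of $T_0$ have in-degree at most $k$.

Put $\nu=m(k+1)$. For $v\in T$ we have $k\le d_\Gamma(v)\le s_v$. By (P2) and (P3),
$$\begin{aligned}
\sum_{v\in T}\Big[\frac{k+1-a_v}{d_\Gamma(v)+1}\Big]&\ge\sum_{v\in T}\frac{k+1-a_v}{s_v+1}\\
&\ge(1+\eta_0-O(b\eta))\nu-\varphi_+(S_0)-O(|S_0|\sqrt{L/d}).
\end{aligned}$$
Here we used that removing $V_0$ changes the sum in (P3) by $O(|V_0|/d)=o(\eta m)$. Lemma 4 and (Q1) now give
$$Z_T(k)-Q(k)\ge\tfrac12\eta\nu-L^2\sqrt\nu+|T_0|-\varphi_+(S_0)-O(|S_0|\sqrt{L/d}).\tag{6}$$

Suppose $G$ is dense. Then $\varphi_+(S_0)=|S_0|=|T_0|$ and $\sqrt{L/d}=o(\eta)$. Also $\nu\ge Q(k)>|T_0|\ge L^5/\eta^2$. So the right side of (6) is positive.

Suppose $G$ is not dense. By (S4), the last three terms of (6) sum to at least $-O(md^{0.03})$.

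* If $k>k_0$, then (5) gives $\eta\nu\ge md^{0.05-o(1)}$ and $\eta^2\nu\ge d^{0.05-o(1)}$. So the right side of (6) is positive.
* If $k\le k_0$, we may use $a'$ instead of $a$. This adds $\sum_{v\in T}(a_v-a_v')/(s_v+1)=\Omega(Km\,d^{0.64}/d)=\Omega(md^{0.04})$ to the right side of (6). That suffices, because $L^2\sqrt\nu\le md^{0.025+o(1)}$ by (5). ∎

## 7. Correcting the degrees outside $A$

Fix the orientation from Lemma 9. Keys at most $(1/2-2b)d$ occur only on the low side. Keys at least $(1/2+2b)d$ occur only on the high side.

Let $H_B$ consist of all edges inside the high side and all edges directed into the low side. Then
$$d_{H_B}(v)=\begin{cases}\kappa(v)&\text{on the low side},\\ \kappa(v)+D-d_A(v)&\text{on the high side}.\end{cases}\tag{7}$$
From now on, regard $q$ as a multiset of $n$ *targets*, containing $q_i$ copies of $i$.

### 7.1. Reserving targets for $A$

Put
$$P=\lfloor|A|/12\rfloor,\qquad\sigma_1=2\lfloor wd\rfloor,\qquad\sigma_i=\lfloor d^{(6-i)/5}\rfloor\quad(2\le i\le6).$$
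Thus $\sigma_6=1$. For each integer $\zeta$ with $|\zeta-d/2|\le wd/10$, we choose a sub-multiset $F_\zeta$ of $|A|$ targets such that:

* $F_\zeta$ consists of $P$ pairs with difference $\sigma_i$ for each $i=1,\dots,6$, and at most $11$ singletons;
* all singletons and all midpoints of pairs equal $\zeta+O(D)$;
* the sum of $F_\zeta$ is $\Sigma F_\zeta=\zeta|A|+O(D)$.

Choose the pairs and singletons one at a time. By (Q3), at any stage at most $O(\eta d)+3|A|/m=O(D)$ values have no unused copy. So the next item can be centred in $[\zeta,\zeta+O(D)]$, and it can also be centred in $[\zeta-O(D),\zeta]$. Take the first option if the targets chosen so far have average below $\zeta$, and the second otherwise. This keeps the accumulated deviation $O(D)$.

Let $\Phi(t)$ be the proportion of elements of $F_\zeta$ that are at most $t$. Apart from the $\sigma_1$-pairs, whose elements are $\zeta\pm wd+o(d)$, all elements are $\zeta+o(d)$. Hence
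$$\begin{aligned}
\Phi(t)&=0&&\text{for }t\le(\tfrac12-2w)d,\\
\Phi(t)&\ge\tfrac1{13}&&\text{for }t\ge(\tfrac12-\tfrac w2)d,\\
\Phi(t)&\le\tfrac{12}{13}&&\text{for }t\le(\tfrac12+\tfrac w2)d.
\end{aligned}\tag{8}$$

### 7.2. Assigning the other targets

List $B$ by increasing key, and assign the remaining targets to it in increasing order. Let $f(v)$ be the target of $v$, and put
$$x_v=\frac{f(v)-d_{H_B}(v)}{d_A(v)}.$$
Give weight $x_v$ to every edge from $v$ to $A$. Together with $H_B$, these weights give $v$ degree exactly $f(v)$.

Define $\gamma(t)=t$ for $t\le\frac12$ and $\gamma(t)=t-1$ for $t>\frac12$. We claim that
$$x_v=\Phi(f(v))+O(1/C)\quad\text{for all }v\in B,\tag{9}$$
$$x_v=\Phi(f(v))+\gamma(\kappa(v)/d)/C+O(b)\quad\text{if }|\kappa(v)-d/2|\ge3bd.\tag{10}$$

Write $\kappa=\kappa(v)$ and $f=f(v)$. The position of $v$ in the list lies between $Z(\kappa-1)$ and $Z(\kappa)$. It also equals $Q(f)-|A|\Phi(f)+O(m)$. By (Z3) and (Q2),
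$$m(f-\kappa)=|A|\Phi(f)+O(\eta n).$$
In particular $f-\kappa=O(D)=o(d)$. By (7), $x_v=(f-\kappa)/D+o(1)$. Since $|A|=(1+o(1))Dm$ and $\eta n=(1+o(1))Dm/C$, this proves (9).

If $\kappa\le(1/2-3b)d$, we can use the sharper estimates (Z2) and (Q1). They give
$$(1+\eta_0)m\kappa=m^*f-|A|\Phi(f)+O(b\eta n).$$
If $\kappa\ge(1/2+3b)d$, counting from the top of the list gives
$$(1+\eta_0)m(d-D-\kappa)=m^*(d-f)-|A|(1-\Phi(f))+O(b\eta n).$$
Substitute $(1+\eta_0)m=m^*+\eta m$ and divide by $Dm^*$. Both equations yield (10).

**Lemma 10.** *For every permitted $\zeta$, the following hold.*

1. *$0\le x_v\le1$ for all $v\in B$.*
2. *Let $W=\{v\in B:d/5<\kappa(v)\le2d/5\}$. Then $1/(6C)\le x_v\le1/2$ for $v\in W$, and every $u\in A$ has at least $d/10$ neighbours in $W$.*
3. *For every $u\in A$, $\sum_{v\in N(u)\cap B}x_v=d-\zeta+O(bd)$.*

*Proof.* (1) If $|\kappa(v)-d/2|<3bd$, the claim follows from (8) and (9), since $C$ is large.

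Suppose $\kappa(v)\le(1/2-3b)d$. Then $x_v<1$ by (8) and (9). If $\kappa(v)\ge d/5$, then (10) gives $x_v\ge1/(5C)-O(b)>0$. Otherwise, by (Z1), at least $Q(\kappa(v)-1)$ vertices precede $v$ in the list. So $f(v)\ge\kappa(v)$, which means $x_v\ge0$.

Suppose $\kappa(v)\ge(1/2+3b)d$. Then $x_v>0$ by (8) and (9). If $d^-(v)\ge d/5$, then (10) gives $x_v<1$. Otherwise, by (Z1), at least $Q'(d^-(v)-1)$ vertices follow $v$ in the list. So $f(v)\le d-d^-(v)=d_{H_B}(v)+d_A(v)$, which means $x_v\le1$.

(2) This follows from (8), (10) and (Z4).

(3) By (Z4), estimate (10) applies to all but $O(bd)$ neighbours of $u$. On $N(u)\cap B$, both $\kappa/d$ and $f/d$ have distribution functions within $O(b)$ of that of the uniform distribution. The functions $\Phi$ and $\gamma$ are bounded by $1$ and have total variation at most $2$. Integration by parts gives
$$\frac1d\sum_{v\in N(u)\cap B}x_v=\int_0^1\Phi(td)\,dt+\frac1C\int_0^1\gamma(t)\,dt+O(b)=1-\frac\zeta d+O(b).\qquad∎$$

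### 7.3. Matching the total degree of $A$

For the degrees in $A$ to sum to $\Sigma F_\zeta$, the number of edges used inside $A$ must be
$$e_\zeta=\frac12\Big(\Sigma F_\zeta-\sum_{v\in B}x_vd_A(v)\Big)=\Sigma F_\zeta-\frac12\sum_iiq_i+e(H_B).$$
This is an integer because $q$ is admissible.

By Lemma 10(3), $e_\zeta=|A|(\zeta-d/2+O(bd))$. Since $b$ is much smaller than $w$, this is negative for the smallest permitted $\zeta$ and positive for the largest. The second formula for $e_\zeta$ shows that $e_{\zeta+1}-e_\zeta=|A|+O(D)=O(|A|)$.

We can therefore fix $\zeta$ with $0\le e_\zeta=O(|A|)$, and then $\zeta=d/2+O(bd)$. Write $F=F_\zeta$. The graph $G[A]$ has at least $|A|D/3>e_\zeta$ edges. Let $H_A$ consist of any $e_\zeta$ of them.

For $u\in A$, let $g(u)$ be $d_{H_A}(u)$ plus the total weight of the edges from $u$ to $B$. Since $d_{H_A}(u)=o(d)$,
$$\sum_{u\in A}g(u)=\Sigma F,\qquad g(u)=d/2+O(bd)\quad(u\in A).\tag{11}$$

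## 8. Correcting the degrees in $A$

We now change only the weights on $\Lambda=G[A,W]$, and we keep the weighted degree of each vertex of $W$ fixed. In $\Lambda$, the vertices of $W$ have degree $(1+o(1))D$. The vertices of $A$ have degree between $d/10$ and $d$.

For $U\subseteq A$, put
$$\operatorname{cap}(U)=\sum_{v\in W}\min\{d_U(v),d_{A\setminus U}(v)\}.$$
A bijection from $A$ to $F$ turns the pairs of difference $\sigma_i$ into a matching $M_i$ on $A$. Its edges need not be edges of $G$. Let $\partial_i(U)$ be the number of edges of $M_i$ with exactly one end in $U$.

**Lemma 11.** *Let $c_0=10^{-5}$. The bijection can be chosen so that, for all $i$ and all $U\subseteq A$,*
$$\operatorname{cap}(U)/d+\partial_i(U)\ge c_0\min\{|U|,|A\setminus U|\}.$$

*Proof.* We approximate sets by unions of few neighbourhoods, in the spirit of Sapozhenko's container method [13].

Take a uniformly random bijection. For a fixed $X\subseteq A$ with $|X|\le2|A|/3$,
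$$\mathbb E\,\partial_i(X)=\frac{2P|X|(|A|-|X|)}{|A|(|A|-1)}\ge\frac{|X|}{20}.$$
Expose the images of the elements of $X$ one at a time. The martingale differences are at most $2$, so Azuma's inequality gives $\mathbb P(\partial_i(X)<|X|/40)\le e^{-\Omega(|X|)}$.

Call $X$ *simple* if, for some $t\ge1$, it is the union of the $\Lambda$-neighbourhoods of $t$ vertices of $W$ and $t\sqrt D\le|X|\le2|A|/3$. We have $\sum_{t\ge1}6n^te^{-\Omega(t\sqrt D)}=o(1)$. So we can fix a bijection with $\partial_i(X)\ge|X|/40$ for all $i$ and all simple $X$.

Now consider $U\subseteq A$. By symmetry assume $1\le|U|\le|A|/2$. We may also assume $\operatorname{cap}(U)\le c_0d|U|$. Let $W_U=\{v\in W:d_U(v)>d_{A\setminus U}(v)\}$. Then $|W_U|\le3d|U|/D$, and
$$e(W_U,A\setminus U)+e(W\setminus W_U,U)=\operatorname{cap}(U).$$

Sample each vertex of $W_U$ independently with probability $200/d$. Let $t$ be the size of the sample, and let $X$ be its neighbourhood in $\Lambda$. Then $\mathbb Et\le600|U|/D$ and $\mathbb E|X\setminus U|\le200c_0|U|$.

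At most $20c_0|U|$ vertices of $U$ have $d/20$ or more neighbours in $W\setminus W_U$. Every other vertex of $U$ has at least $d/20$ neighbours in $W_U$, and so lies outside $X$ with probability at most $e^{-10}$. Thus
$$\mathbb E|X\triangle U|\le(220c_0+e^{-10})|U|\le|U|/300.$$
By Markov's inequality, some outcome has $|X\triangle U|\le|U|/100$ and $t\le1800|U|/D$. This $X$ is simple, so
$$\partial_i(U)\ge|X|/40-|X\triangle U|\ge|U|/100.\qquad∎$$

*Completion of the proof of Proposition 5.* Fix the bijection from Lemma 11. If $u\in A$ corresponds to a singleton, let $f(u)$ be that target. Otherwise, let $f(u)$ provisionally be the midpoint of its pair. To *split* a pair is to give its two targets to its two vertices, in either order. Splitting preserves $\sum_{u\in A}f(u)=\Sigma F$.

We perform six rounds. Throughout, $g$ refers to the current weights. The weighted degrees in $B$ never change, so $\sum_{u\in A}g(u)=\Sigma F$ at all times. At the start of round $i$, the pairs of $M_1,\dots,M_{i-1}$ have been split, and
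$$|f(u)-g(u)|\le c_0\sigma_i/2\qquad(u\in A).\tag{12}$$
For $i=1$ this follows from (11), because $b$ is much smaller than $w$.

*Routing.* Form a network on $A\cup W$. Give each edge of $\Lambda$ capacity $\sigma_i/(2d)$, and each edge of $M_i$ capacity $\sigma_i/2$. Put supply $f(u)-g(u)$ at each $u\in A$, and supply $0$ on $W$.

A vertex set that meets $A$ in $U$ has cut capacity at least
$$\frac{\sigma_i}2\Big(\frac{\operatorname{cap}(U)}d+\partial_i(U)\Big)\ge\frac{c_0\sigma_i}2\min\{|U|,|A\setminus U|\}\ge\Big|\sum_{u\in U}(f(u)-g(u))\Big|.$$
So the supplies can be routed, by (T4). For each edge $uv$ of $\Lambda$ with $u\in A$, add the signed flow from $u$ to $v$ to its weight. The weighted degrees in $W$ are unchanged.

Now $g(u)=f(u)$ at every $u\in A$ not covered by $M_i$. If $uu'\in M_i$ has targets $k$ and $k+\sigma_i$, then
$$g(u),g(u')\in[k,k+\sigma_i],\qquad g(u)+g(u')=2k+\sigma_i.\tag{13}$$

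*Splitting and smoothing, for $i\le5$.* Split the pairs of $M_i$ independently at random so that $\mathbb Ef(u)=g(u)$. This is possible by (13). Put $\varepsilon(u)=f(u)-g(u)$. These errors have mean zero and absolute value at most $\sigma_i$. They vanish outside $M_i$ and are independent between pairs.

By Hoeffding's inequality, some splitting satisfies
$$E_v:=\sum_{u\in N_\Lambda(v)}\frac{\varepsilon(u)}{d_\Lambda(u)}=O\Big(\frac{\sigma_i\sqrt{DL}}d\Big)\qquad\text{for all }v\in W.$$
Add $\varepsilon(u)/d_\Lambda(u)-E_v/d_\Lambda(v)$ to the weight of each edge $uv$ of $\Lambda$. Again the weighted degrees in $W$ are unchanged. The new error at $u\in A$ is
$$f(u)-g(u)=\sum_{v\in N_\Lambda(u)}\frac{E_v}{d_\Lambda(v)}=O\big(\sigma_i\sqrt{L/D}\big)=o(\sigma_{i+1}),$$
because $D\ge d^{1/2-o(1)}$ and $\sigma_i/\sigma_{i+1}=O(d^{1/5})$. This gives (12) for the next round.

Round $i$ changes each weight by $O(\sigma_i/d)$. Over all six rounds the total change is $O(w)$, which is less than $1/(6C)$. By Lemma 10, all weights remain in $[0,1]$.

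*The last round.* After the routing in round $6$, each pair $uu'\in M_6$, with targets $k$ and $k+1$, has $g(u)=k+a$ and $g(u')=k+1-a$ for some $a\in[0,1]$. Add an auxiliary vertex for this pair. Join it to $u$ with weight $1-a$ and to $u'$ with weight $a$.

The $A$–$B$ edges and the auxiliary edges now form a bipartite graph with weights in $[0,1]$ and integer weighted degrees. By (T4), it has a subgraph with exactly these degrees. Delete the auxiliary vertices from this subgraph, add $H_A\cup H_B$, and call the result $H$.

Each auxiliary vertex had degree $1$. So the two vertices of each pair of $M_6$ have their two targets as degrees in $H$, in some order. Every other vertex $v$ has degree $f(v)$. Hence the multiset of degrees of $H$ is exactly $q$. ∎

## References

1. N. Alon, On the edge-expansion of graphs, *Combin. Probab. Comput.* 6 (1997).
2. N. Alon and F. Wei, Irregular subgraphs, *Combin. Probab. Comput.* 32 (2023); arXiv:2108.02685.
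3. T. Cao, Q. Tang and H. Wu, Irregular subgraph in a regular graph, arXiv:2607.06465 (2026).
4. H. Finner, A generalization of Hölder's inequality and some probability inequalities, *Ann. Probab.* 20 (1992).
5. J. Fox, S. Luo and H. T. Pham, On random irregular subgraphs, arXiv:2207.13651.
6. A. Frieze, R. J. Gould, M. Karoński and F. Pfender, On graph irregularity strength, *J. Graph Theory* 41 (2002).
7. D. Gavinsky, S. Lovett, M. Saks and S. Srinivasan, A tail bound for read-$k$ families of functions, *Random Structures Algorithms* 47 (2015).
8. L. Goldstein, Bounds on the constant in the mean central limit theorem, *Ann. Probab.* 38 (2010); arXiv:0906.5145.
9. B. Lužar, J. Przybyło and R. Soták, Degree-balanced decompositions of cubic graphs, arXiv:2408.16121.
10. J. Ma and S. Xie, Finding irregular subgraphs via local adjustments, arXiv:2406.05675.
11. R. Montgomery, A. Pokrovskiy and B. Sudakov, Nearly-uniform degree distributions in spanning subgraphs, arXiv:2606.30612 (2026).
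12. E. Räty, B. Sudakov and I. Tomon, Positive discrepancy, MaxCut, and eigenvalues of graphs, arXiv:2311.02070.
13. A. A. Sapozhenko, On the number of connected subsets with given cardinality of the boundary in bipartite graphs, *Metody Diskret. Analiz.* 45 (1987).
14. K. Tikhomirov and P. Youssef, The spectral gap of dense random regular graphs, *Ann. Probab.* 47 (2019); arXiv:1610.01765.
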